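\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\Min}{Min}

\title{Flats of More Than Half the Dimension Force Flat Tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The flat closing problem asks whether a flat in the universal covering of a closed non-positively curved manifold must be reflected by a free abelian subgroup of the fundamental group. Bangert and Schroeder gave a positive answer for real analytic metrics. For smooth metrics, Schroeder did so for flats of codimension one. We show that, for every smooth metric, a flat of dimension~$k$ in dimension~$n>k$ produces a subgroup~$\Z^{2k-n+1}$. In particular, a flat of more than half the dimension always forces a subgroup~$\Z^2$, and hence a totally geodesic immersed flat torus.
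\end{abstract}
\maketitle

\section{Introduction}

Flats are the Euclidean subspaces of a non-positively curved space. In the universal covering of a closed manifold of non-positive curvature they are closely tied to the fundamental group. Every subgroup~$\Z^k$ gives rise to a flat of dimension~$k$ \cite{gw,ly}, and the group is word-hyperbolic if and only if there is no flat plane \cite[III.H.1.5]{bh}.

The \emph{flat closing problem} \cite[Problem~65]{yau} asks for the converse: does a flat of dimension~$k\ge2$ force a subgroup~$\Z^k$, or at least a subgroup~$\Z^2$? Bangert and Schroeder proved that it does if the metric is real analytic~\cite{bs}. For singular spaces even the weak form fails: Martelli constructed a compact locally CAT(0) space whose fundamental group is not hyperbolic and contains no~$\Z^2$ \cite{martelli}. For smooth metrics, closing theorems are known in dimension three~\cite{buyalo} and, more generally, for flats of codimension one~\cite{schroeder}. Constantine, Lafont, McReynolds and Thompson proved one for flats that have a flat tubular neighbourhood~\cite{clmt}. We know of no earlier result for smooth metrics that applies in higher codimension without an additional hypothesis.

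We solve the $\Z^2$-form of the problem for all flats of more than half the dimension. More precisely, our results are the following:

\begin{thm}\label{mainthm}
Let $M$ be a closed connected smooth Riemannian $n$-manifold of non-positive sectional curvature whose universal covering contains a flat of dimension~$k<n$. Then $\pi_1(M)$ contains a free abelian subgroup of rank at least~$2k-n+1$. In particular, if $k>n/2$, then $\pi_1(M)$ contains~$\Z^2$.
\end{thm}

\begin{thm}\label{typethm}
Let $M$ be a closed connected smooth Riemannian $n$-manifold of non-positive sectional curvature whose universal covering contains a flat of type~$(l,d)$. Then $\pi_1(M)$ contains a free abelian subgroup of rank at least~$l+d-n$. If $d<n$, it contains one of rank at least~$l+d-n+1$.
\end{thm}

For $k=n-1$, Theorem~\ref{mainthm} is Schroeder's theorem. It says nothing beyond the trivial if $k\le n/2$, and we do not claim that the given flat is itself periodic.

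The terms in these statements have the following meaning.

\begin{defi}
Let $X$ be a complete simply connected manifold of non-positive curvature and let $l\ge0$.
\begin{itemize}
\item An \emph{$l$-flat} is the image of a distance-preserving map~$\R^l\to X$.
\item Two flats are \emph{parallel} if their Hausdorff distance is finite. The union of all flats parallel to a flat is a closed convex set, its \emph{parallel set}.
\item An $l$-flat has \emph{type}~$(l,d)$ if its parallel set has dimension~$d$.
\end{itemize}
\end{defi}

The idea of the proof is to maximise the sum~$l+d$ rather than the dimension~$l$. If nearby translates of a flat are always parallel to it, then the parallel set is periodic and we obtain a subgroup~$\Z^l$. Otherwise we follow two nearby flats until they separate, and pass to a limit. In the limit, either the flats \emph{branch} along a hyperplane, whose parallel set then has larger dimension, or one flat \emph{drifts} through the parallel set of the other. Drift leads to a flat of dimension~$l+1$ without decreasing~$d$, which maximality forbids. Branching lowers~$l$ by one but raises~$d$, so it can happen at most $n-d$ times. This gives the rank~$l+d-n$. A closer look at the last branching recovers one more dimension.

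Several ingredients have precedents. Producing a half-space by recentring at the first point of separation is a standard device in the dynamics of $\Z^l$-actions \cite{bl}. Parallel sets of subflats are central to the work of Bangert and Schroeder~\cite{bs}. The comparison of two overlapping copies of a maximal cross-section is used in~\cite{clmt}, where the cross-section is flat and of full dimension. The new points are the monotone quantity~$l+d$ and the dichotomy of Proposition~\ref{dichotomy}, which allows curved and unbounded cross-sections of any codimension.

Section~\ref{flatsec} collects the facts on convex sets and parallel sets that we need. In Section~\ref{dynsec} we treat flats as orbits of an $\R^l$-action and derive the dichotomy and a closing criterion. The two theorems are proved in Section~\ref{proofsec}, and Section~\ref{appsec} lists some consequences. A lemma on Killing fields is postponed to the Appendix.

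\section{Flats and their parallel sets}\label{flatsec}

From now on, $M$ is a closed connected smooth Riemannian $n$-manifold of non-positive curvature with $n\ge1$. We write $X$ for its universal covering and $\Gamma$ for the deck transformation group, which is infinite and torsion-free. The closed ball of radius~$r$ around~$p$ is denoted by~$B(p,r)$.

\subsection{Convex sets}

A non-empty closed convex set~$C\subset X$ is the closure of a connected totally geodesic submanifold~$\inte C$, its relative interior \cite[Theorem~1.6]{cg}. We set $\dim C:=\dim\inte C$. Distance-preserving maps from~$C$ to~$X$ have convex image and restrict to totally geodesic embeddings of~$\inte C$.

\begin{defi}
Let $C\subset X$ be closed and convex.
\begin{itemize}
\item A point~$p\in\inte C$ is \emph{$r$-deep} in~$C$ if $\exp_p v\in C$ for all $v\in T_p\inte C$ with~$|v|\le r$.
\item A vector field along~$C$ is \emph{parallel} if it is parallel along every geodesic in~$C$.
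\end{itemize}
\end{defi}

\begin{lem}\label{deeplem}
Let $C\subset C'$ be closed convex sets of the same dimension, and let $p$ be $r$-deep in~$C$. Then $C'\cap B(p,r)\subset C$.
\end{lem}
\begin{proof}
For $p'\in\inte C'$, the set~$C'$ lies in the smooth submanifold $N=\exp_{p'}(T_{p'}\inte C')$. Hence all geodesics from~$p$ into~$C'$ are tangent to~$T_pN$. This space contains $T_p\inte C$ and has the same dimension.
\end{proof}

\begin{lem}\label{parlem}
Let $c_0,c_1\colon[0,1]\to X$ be geodesics such that $d(c_0(t),c_1(t))$ is constant. Then $c_1'(0)$ is the parallel translate of~$c_0'(0)$ along the geodesic from $c_0(0)$ to~$c_1(0)$.
\end{lem}
\begin{proof}
Let $\beta_t\colon[0,1]\to X$ be the geodesic from $c_0(t)$ to~$c_1(t)$, and let $J$ be the variation field at~$t=0$. The energy of~$\beta_t$ is constant. The second variation formula has no boundary terms because $c_0$ and~$c_1$ are geodesics. Thus
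\[ 0=\int_0^1\bigl(|J'|^2-\langle R(J,\beta_0')\beta_0',J\rangle\bigr)\ge\int_0^1|J'|^2. \qedhere\]
\end{proof}

\subsection{Parallel sets and their limits}

Let $\F_l$ be the space of distance-preserving maps~$\R^l\to X$, with the topology of locally uniform convergence. Its elements are also called flats. The group~$\Gamma$ acts cocompactly on~$\F_l$, and $\R^l$ acts by translation of the argument.

We recall the structure of the parallel set~$P(\varphi)$ of a flat~$\varphi\in\F_l$ \cite[II.2.12--2.15]{bh}. The \emph{cross-section}~$Y_\varphi$ is the set of points of~$P(\varphi)$ whose nearest point in~$\varphi(\R^l)$ is~$\varphi(0)$. It is closed and convex, with base point~$\varphi(0)$. There is an isometry
\[ \Phi_\varphi\colon\R^l\times Y_\varphi\longrightarrow P(\varphi),\qquad \Phi_\varphi(x,\varphi(0))=\varphi(x),\quad\Phi_\varphi(0,y)=y, \]
under which the flats parallel to~$\varphi$ are the sets~$\R^l\times\{y\}$. We use two further standard facts.
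\begin{itemize}
\item[(P1)] A flat contained in a bounded neighbourhood of a flat~$E$ is parallel to a subflat of~$E$.
\item[(P2)] If $\iota\colon\R^l\times Z\to X$ preserves distances and $\iota(\cdot,a)=\varphi$, then $\iota(0,Z)\subset Y_\varphi$ and $\iota(x,z)=\Phi_\varphi(x,\iota(0,z))$.
\end{itemize}

Convergence of closed subsets of~$X$ is meant in the pointed Hausdorff sense.

\begin{defi}
Let $(\varphi_j)$ be a convergent sequence in~$\F_l$ with $Y_{\varphi_j}\to Y$. Let $\xi_j\in\R^l$ and $\gamma_j\in\Gamma$ be such that $\gamma_j\varphi_j(\xi_j)$ is bounded. By the Arzel\`a--Ascoli theorem, along a subsequence the formula
\[ \iota(x,y):=\lim_j\gamma_j\Phi_{\varphi_j}(\xi_j+x,y_j),\qquad\text{where } Y_{\varphi_j}\ni y_j\to y, \]
defines a distance-preserving map~$\iota\colon\R^l\times Y\to X$. We call~$\iota$ a \emph{limit of translates} of~$(\varphi_j)$.
\end{defi}

\subsection{Extremal flats}

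\begin{defi}
Let $q$ be the maximum of~$l+d$ over the types~$(l,d)$ of all flats in~$X$. A flat of type~$(l,d)$ is \emph{extremal} if $l+d=q$.
\end{defi}

Points have type~$(0,n)$, so $q\ge n$. We use extremality mainly through the next lemma, which says that the cross-section cannot be slid into itself.

\begin{lem}\label{noslide}
Let $\varphi\in\F_l$ be extremal, let $Y=Y_\varphi$, $a\in Y$ and $\varepsilon>0$. Let $V$ be a parallel vector field of length~$\varepsilon$ along~$Y\cap B(a,2\varepsilon)$. Then no distance-preserving map~$\Psi\colon Y\to Y$ agrees with~$\exp\circ V$ on~$Y\cap B(a,2\varepsilon)$.
\end{lem}
\begin{proof}
Suppose that $\Psi$ is such a map, and let $y\in Y':=Y\cap B(a,\varepsilon)$. The geodesic from $y$ to~$\Psi y$ lies in~$Y\cap B(a,2\varepsilon)$, so its final velocity is~$V(\Psi y)$. Hence $\Psi y$ is the midpoint of $y$ and~$\Psi^2y$. Applying powers of~$\Psi$, we find a geodesic ray~$\rho_y$ in~$Y$ of speed~$\varepsilon$ with $\rho_y(N)=\Psi^Ny$ for all integers~$N\ge0$. By convexity, $d(\rho_y(t),\rho_z(t))\le d(y,z)$ for $y,z\in Y'$ and~$t\ge0$.

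Choose $\gamma_N\in\Gamma$ such that $\gamma_N\Psi^Na$ is bounded. Along a subsequence, the maps
\[ (x,t,y)\longmapsto\gamma_N\Phi_\varphi\bigl(x,\rho_y(N+t)\bigr) \]
converge on $\R^l\times\R\times Y'$. For each~$y$ the limit parametrises an $(l+1)$-flat, and these flats are parallel to each other. The restriction of the limit to~$t=0$ preserves distances on~$\R^l\times Y'$. We have thus found an $(l+1)$-flat whose parallel set has dimension at least $l+\dim Y'=\dim P(\varphi)$. This contradicts the extremality of~$\varphi$.
\end{proof}

\section{A dynamical point of view}\label{dynsec}

We now study a flat through its orbit closure in~$\F_l$. On minimal sets the parallel sets vary continuously (Section~\ref{minsec}). This allows us to analyse how nearby flats separate (Section~\ref{dichsec}) and to obtain a closing criterion (Section~\ref{closesec}).

\subsection{Minimal sets}\label{minsec}

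\begin{defi}
A \emph{minimal set} is a non-empty closed $\Gamma\times\R^l$-invariant subset of~$\F_l$ that is minimal with these properties.
\end{defi}

Since $\Gamma\backslash\F_l$ is compact, every orbit closure contains a minimal set.

\begin{lem}\label{minlem}
Let $\M\subset\F_l$ be a minimal set.
\begin{enumerate}
\item For $\varphi,\psi\in\M$ there is a base point preserving, distance-preserving map~$Y_\varphi\to Y_\psi$, and every such map is onto.
\item If $\varphi_j\to\varphi$ in~$\M$, then $Y_{\varphi_j}\to Y_\varphi$.
\end{enumerate}
\end{lem}
\begin{proof}
The flat~$\psi$ lies in the orbit closure of~$\varphi$. So a limit of translates of the constant sequence~$\varphi$ provides, by~(P2), a map~$Y_\varphi\to Y_\psi$ as required. There is also such a map~$Y_\psi\to Y_\varphi$. Composing any two such maps gives a distance-preserving self-map of~$Y_\psi$ that fixes the base point. It maps each of the compact balls around the base point into itself, and hence onto itself. This proves~(1).

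For~(2), choose pointed isometries~$Y_\varphi\to Y_{\varphi_j}$. By~(P2), each subsequential limit is a pointed distance-preserving map~$Y_\varphi\to Y_\varphi$. It is onto by~(1).
\end{proof}

\begin{defi}
A minimal set is \emph{extremal of type~$(l,d)$} if its elements~$\varphi$ are extremal flats of type~$(l,d)$ with $\varphi(0)\in\inte Y_\varphi$.
\end{defi}

\begin{rem}\label{minrem}
Let $\varphi$ be an extremal flat of type~$(l,d)$. Replacing it by a parallel flat, we can arrange that $\varphi(0)\in\inte Y_\varphi$. Then every minimal set in the orbit closure of~$\varphi$ is extremal of type~$(l,d)$. Indeed, the cross-section of each flat in the orbit closure contains a pointed isometric copy of~$Y_\varphi$, and it cannot have larger dimension.
\end{rem}

\subsection{Branching and drift}\label{dichsec}

The following dichotomy is the core of the argument.

\begin{prop}\label{dichotomy}
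Let $l\ge1$, and let $(\varphi_j)$ and $(\varphi_j')$ be sequences in~$\F_l$ with the same limit~$\varphi$, such that $\varphi_j$ and~$\varphi_j'$ are never parallel. Suppose that $Y_{\varphi_j}$ and~$Y_{\varphi'_j}$ converge to the same set~$Y$, and that $a:=\varphi(0)$ is $3\varepsilon$-deep in~$Y$, where~$\varepsilon>0$. Let $d:=l+\dim Y$.

Then there is a limit $\iota\colon\R^l\times Y\to X$ of translates of~$(\varphi_j)$ such that one of the following holds for $\psi:=\iota(\cdot,a)$ and $i:=\iota(0,\cdot)\colon Y\to Y_\psi$.
\begin{itemize}
\item[(B)] \emph{Branching.} There is a linear hyperplane~$H\subset\R^l$ with $\dim P(\psi|_H)>d$.
\item[(D)] \emph{Drift.} There is a distance-preserving map~$i'\colon Y\to Y_\psi$ such that the closed convex set $\Omega:=\{y\in Y\mid i'(y)\in i(Y)\}$ has these properties:
\begin{enumerate}
\item There is a parallel vector field~$V$ of length~$\varepsilon$ along~$\Omega$ with $\exp V(y)\in Y$ and $i'(y)=i(\exp V(y))$ for all~$y\in\Omega$.
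\item If $Z\ni a$ is a connected set of $3\varepsilon$-deep points of~$Y$, then $\Omega$ contains the closed $2\varepsilon$-neighbourhood of~$Z$ in~$Y$.
\end{enumerate}
\end{itemize}
\end{prop}

\begin{proof}
We abbreviate $\Phi_j:=\Phi_{\varphi_j}$ and $\Phi_j':=\Phi_{\varphi_j'}$.

\emph{The first point of separation.} The function $u_j(x):=d\bigl(\varphi_j'(x),\varphi_j(\R^l)\bigr)$ is unbounded by~(P1), and $u_j\to0$ locally uniformly. For large~$j$, let $x_j$ be a point of minimal norm with $u_j(x_j)=\varepsilon$. Then $|x_j|\to\infty$, and $u_j\le\varepsilon$ on the ball of radius~$|x_j|$ around~$0$. Let $\varphi_j(\xi_j)$ be the point of~$\varphi_j(\R^l)$ nearest to~$\varphi_j'(x_j)$.

Pass to a subsequence and choose $\gamma_j\in\Gamma$ such that $x_j/|x_j|\to\nu$ and such that the maps $\gamma_j\Phi_j(\xi_j+\cdot,\cdot)$ and $\gamma_j\Phi'_j(x_j+\cdot,\cdot)$ converge to limits of translates
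\[ \iota,\iota'\colon\R^l\times Y\longrightarrow X. \]
The point of~$\psi(\R^l)$ nearest to~$\iota'(0,a)$ is~$\psi(0)$, at distance~$\varepsilon$. Moreover,
\begin{equation}\label{halfspace}
d\bigl(\iota'(x,a),\psi(\R^l)\bigr)\le\varepsilon\qquad\text{for all } x\in A:=\{x\in\R^l\mid\langle x,\nu\rangle\le0\}.
\end{equation}
By~(P1), the flat $\iota'(\nu^\perp\times\{a\})$ is parallel to~$\psi(H)$ for some linear hyperplane~$H$. Hence $P:=P(\psi|_H)$ contains the images of both $\iota$ and~$\iota'$. If $\dim P>d$, we are in case~(B). So assume that $\dim P=d$.

\emph{The limit flats are parallel.} All points of~$\psi(\R^l)$ are $3\varepsilon$-deep in the image of~$\iota$. By~\eqref{halfspace} and Lemma~\ref{deeplem}, this image contains $\iota'(A\times\{a\})$. The $Y$-component of $\iota^{-1}\circ\iota'(\cdot,a)\colon A\to\R^l\times Y$ is bounded and maps rays to geodesic rays, so it is constant on every ray in~$A$. Any two points of~$A$ are the origins of two intersecting rays in~$A$, or lie on one ray. Thus this component is a constant~$a'$.

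Geodesics in~$X$ extend uniquely, and so $\iota'(\R^l\times\{a\})=\iota(\R^l\times\{a'\})$. The nearest point condition gives $\iota'(0,a)=\iota(0,a')$. By~(P2), the map $i':=\iota'(0,\cdot)$ takes values in~$Y_\psi$. We have $a\in\Omega$ and $d(i(a),i'(a))=\varepsilon$. Since $P(\psi)\subset P$, we also have $\dim Y_\psi=\dim Y$.

\emph{The drift is parallel.} For $y\in\Omega$, let $c_y\colon[0,1]\to Y$ be the geodesic from $y$ to~$i^{-1}i'(y)$, and let $V(y):=c_y'(0)$. Choose points $y_j'\in Y_{\varphi_j'}$ converging to~$y$ and geodesics~$c_{y,j}$ in~$Y_{\varphi_j}$ converging to~$c_y$. Consider the two geodesics
\[ t\longmapsto\Phi_j'(tx_j,y_j')\qquad\text{and}\qquad t\longmapsto\Phi_j\bigl(t\xi_j,c_{y,j}(t)\bigr),\qquad t\in[0,1]. \]
Their initial points both converge to~$y$. After applying~$\gamma_j$, their end points both converge to~$i'(y)$. By convexity of the distance function, their distance tends to zero uniformly in~$t$. Consequently, for $y,z\in\Omega$ and $t\in[0,1]$,
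\[ d\bigl(c_y(t),c_z(t)\bigr)=\lim_jd\bigl(\Phi_j'(tx_j,y_j'),\Phi_j'(tx_j,z_j')\bigr)=d(y,z). \]
By Lemma~\ref{parlem}, $V$ is parallel. Its length is $|V(a)|=\varepsilon$. This proves~(1).

For~(2), let $y\in\Omega\cap Z$ and $z\in Y$ with $d(y,z)\le2\varepsilon$. Then $d(i'(z),i(y))\le3\varepsilon$, and Lemma~\ref{deeplem} applied to $i(Y)\subset Y_\psi$ gives~$z\in\Omega$. In particular, $\Omega\cap Z$ is open and closed in~$Z$. It contains~$a$, so it equals~$Z$, and (2) follows.
\end{proof}

\subsection{A closing criterion}\label{closesec}

\begin{defi}
\begin{itemize}
\item For $\varphi\in\F_l$, let $\Lambda_\varphi$ be the group of all $\gamma\in\Gamma$ such that $\gamma\varphi$ is parallel to~$\varphi$. The flat~$\varphi$ is \emph{weakly periodic} if $\varphi(\R^l)$ lies in a bounded neighbourhood of the orbit~$\Lambda_\varphi\cdot\varphi(0)$.
\item An extremal minimal set~$\M$ of type~$(l,d)$ \emph{branches} if $\dim P(\varphi|_H)>d$ for some $\varphi\in\M$ and some linear hyperplane~$H\subset\R^l$.
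\end{itemize}
\end{defi}

If $\M$ branches, then $\varphi|_H$ is an extremal flat of type~$(l-1,d+1)$, by the definition of~$q$. In particular, minimal sets of type~$(l,n)$ never branch.

\begin{prop}\label{closing}
Let $l\ge1$, and let $\M\subset\F_l$ be an extremal minimal set that does not branch. Then all flats in~$\M$ are weakly periodic.
\end{prop}
\begin{proof}
We first show that the parallel classes are open in~$\M$. Otherwise, there are $\varphi\in\M$ and a sequence $\varphi_j'\to\varphi$ in~$\M$ of flats not parallel to~$\varphi$. By Lemma~\ref{minlem}(2), Proposition~\ref{dichotomy} applies with $\varphi_j=\varphi$, $Y=Y_\varphi$ and sufficiently small~$\varepsilon$. The resulting flat~$\psi$ lies in~$\M$, so (B) is excluded. In case~(D), the map $i\colon Y\to Y_\psi$ is onto by Lemma~\ref{minlem}(1). Hence $\Omega=Y$, and $i^{-1}i'=\exp\circ V$ is a distance-preserving self-map of~$Y$. This contradicts Lemma~\ref{noslide}.

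Now choose a compact set $\mathcal K\subset\M$ with $\Gamma\cdot\mathcal K=\M$. It meets only finitely many parallel classes. Let $\varphi\in\M$, and for each $x\in\R^l$ choose $\gamma_x\in\Gamma$ with $\gamma_x\varphi(x+\cdot)\in\mathcal K$. If $\gamma_x\varphi$ and~$\gamma_{x'}\varphi$ are parallel, then $\gamma_x^{-1}\gamma_{x'}\in\Lambda_\varphi$. So the elements~$\gamma_x^{-1}$ lie in finitely many cosets~$\Lambda_\varphi\gamma$. As $d(\varphi(x),\gamma_x^{-1}\varphi(0))$ is bounded, $\varphi$ is weakly periodic.
\end{proof}

To pass from weakly periodic flats to abelian subgroups, we use three classical results.
\begin{itemize}
\item Auslander's theorem \cite[Theorem~8.24]{ragh}: if $\Lambda$ is a discrete subgroup of a Lie group~$G$ and $R$ is a closed connected solvable normal subgroup, then the closure of the image of~$\Lambda$ in~$G/R$ has solvable identity component.
\item The solvable subgroup theorem \cite[II.7.8]{bh}: solvable subgroups of~$\Gamma$ are finitely generated and virtually abelian.
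\item The flat torus theorem \cite[II.7.1]{bh}: for a subgroup $A\cong\Z^s$ of~$\Gamma$, the set~$\Min(A)$ of points at which all elements of~$A$ attain their minimal displacement is non-empty and convex. It is a union of parallel $s$-flats, on each of which $A$ acts cocompactly by translations.
\end{itemize}

\begin{prop}\label{algebra}
Let $\varphi\in\F_l$ be weakly periodic. Then $\Lambda_\varphi$ has a free abelian normal subgroup~$A$ of rank at least~$l$. If the rank equals~$l$, then $A$ acts cocompactly by translations on a flat parallel to~$\varphi$.
\end{prop}
\begin{proof}
Write $\Lambda=\Lambda_\varphi$ and $Y=Y_\varphi$. The group~$\Isom(Y)$ acts properly on~$Y$. It is a Lie group by the Myers--Steenrod theorem, applied to~$\inte Y$. The action of~$\Lambda$ on~$P(\varphi)=\R^l\times Y$ is free and proper and preserves the splitting. Thus $\Lambda$ is a discrete subgroup of~$G:=\Isom(\R^l)\times\Isom(Y)$.

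Let $p\colon G\to G/\R^l=O(l)\times\Isom(Y)$ be the projection, and let $L$ be the closure of~$p(\Lambda)$. By Auslander's theorem, its identity component~$L^0$ is solvable. Hence $\Lambda_0:=\Lambda\cap p^{-1}(L^0)$ is a solvable normal subgroup of~$\Lambda$, and so it is finitely generated and virtually abelian. For a suitable~$N$, the $N$-th powers in~$\Lambda_0$ generate a free abelian subgroup~$A$ of finite index. This subgroup is normal in~$\Lambda$.

The elements of~$\Lambda$ that move $\varphi(0)$ into a given bounded neighbourhood of~$\varphi(\R^l)$ project to a relatively compact subset of~$L$. They therefore lie in finitely many cosets of~$\Lambda_0$, and so of~$A$. By weak periodicity, $\varphi(\R^l)$ lies in a bounded neighbourhood of an $A$-orbit. Hence it lies in a bounded neighbourhood of one of the $A$-invariant flats in~$\Min(A)$. Both claims now follow from~(P1).
\end{proof}

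\section{Proving the closing theorems}\label{proofsec}

We proceed in two steps. The first produces a subgroup~$\Z^{q-n}$. The second gains one more dimension if some extremal flat has a parallel set of positive codimension.

\subsection{First step -- descent}

\begin{prop}\label{first}
The group~$\Gamma$ contains~$\Z^{q-n}$.
\end{prop}
\begin{proof}
Among the types~$(l,d)$ of extremal flats, choose the one with the largest~$d$. If $l=0$, then $q=n$ and there is nothing to prove. Otherwise, Remark~\ref{minrem} provides an extremal minimal set of this type, which cannot branch by the choice of~$d$. By Propositions~\ref{closing} and~\ref{algebra}, $\Gamma$ contains~$\Z^l$, and $l=q-d\ge q-n$.
\end{proof}

\subsection{Second step -- the last branching}

\begin{prop}\label{second}
If there is an extremal flat of type~$(l,d)$ with $d<n$, then $\Gamma$ contains~$\Z^{q-n+1}$.
\end{prop}
\begin{proof}
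Among the extremal types with~$d<n$, choose the one with the largest~$d$. Since $l=q-d\ge q-n+1$, it suffices to find a subgroup~$\Z^l$. This is trivial for~$l=1$. So let $l\ge2$, and assume for a contradiction that $\Gamma$ contains no~$\Z^l$.

Let $\M$ be an extremal minimal set of type~$(l,d)$. By Propositions~\ref{closing} and~\ref{algebra}, it branches. The choice of~$d$ forces $d=n-1$, and there are $\varphi\in\M$ and a hyperplane~$H$ such that $\varphi|_H$ is extremal of type~$(l-1,n)$.

We may assume that $\varphi|_H$ is weakly periodic. To see this, apply Remark~\ref{minrem} to a suitable flat parallel to~$\varphi|_H$. It gives an extremal minimal set of type~$(l-1,n)$, whose elements are weakly periodic by Proposition~\ref{closing}. One of them is obtained as a limit of translates by elements of~$\Gamma\times H$. Replace $\varphi$ by a subsequential limit of its translates by the same elements. The new~$\varphi$ lies in~$\M$, and $\varphi|_H$ is parallel to a weakly periodic flat of type~$(l-1,n)$.

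We fix the following notation. Let $e$ be a unit vector orthogonal to~$H$, and let
\[ P:=P(\varphi|_H)=H\times Y,\qquad c(s):=\varphi(se),\qquad S:=\Phi_\varphi(\R e\times Y_\varphi). \]
Then $c$ is a line in the strip $S\cong\R\times Y_\varphi$, we have $S\subset Y$, and $P(\varphi)=H\times S$. Let $\Lambda:=\Lambda_{\varphi|_H}$, and let $A\subset\Lambda$ be the subgroup from Proposition~\ref{algebra}. It has rank exactly~$l-1$, so it acts on the factor~$H$ as a lattice of translations and fixes a point of~$Y$.

\emph{Every subgroup~$A'\subset A$ of finite index has bounded fixed point set~$Y_0$ in~$Y$.} The flat torus theorem gives $\Min(A')=H\times Y_0$. The centraliser~$C$ of~$A'$ in~$\Gamma$ acts cocompactly on this set. Indeed, if $\gamma$ moves a point of~$\Min(A')$ into a fixed compact set, then there are only finitely many possibilities for the conjugates by~$\gamma$ of a given basis of~$A'$. So such~$\gamma$ lie in finitely many cosets~$\gamma C$.

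Hence $C/A'$ acts properly and cocompactly on the proper CAT(0) space~$Y_0$. By Swenson's theorem \cite[Theorem~11]{swenson}, a group acting in this way on an unbounded space has an element of infinite order. A lift of such an element would generate~$\Z^l$ together with~$A'$. So $Y_0$ is bounded.

\emph{The set~$P$ is uniformly thick along~$c$.} As $A$ is normal in~$\Lambda$, the group~$\Lambda$ preserves the fixed point set of~$A$ in~$Y$ and fixes its circumcentre~$o$. The closure of the image of~$A$ in~$\Isom(Y)$ is therefore a compact abelian Lie group. Its identity component is a torus~$T$, and the preimage of~$T$ has finite index in~$A$. So the fixed point set of~$T$ is bounded.

If every element of~$T$ had bounded displacement on~$c([0,\infty))$, then $T$ would fix the ray from~$o$ asymptotic to~$c$ pointwise. Hence some element of~$T$ has unbounded displacement there, and it lies on a one-parameter subgroup. By Lemma~\ref{killing} in the Appendix, there is an $\varepsilon>0$ with
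\begin{equation}\label{thick}
B(c(s),3\varepsilon)\subset P\qquad\text{for all sufficiently large } s.
\end{equation}

\emph{Translates of~$P$ drift.} Choose $s_j$ with $s_{j+1}-s_j\to\infty$ and $\gamma_j\in\Gamma$ such that $\gamma_j\varphi(s_je+\cdot)$ converges to a flat~$\varphi^*\in\M$ and $\gamma_jY$ converges to a set~$Y^*$. By Lemma~\ref{minlem}, $Y^*$ contains the strip $S^*\cong\R\times Y_{\varphi^*}$ of~$\varphi^*$, as the limit of the strips~$\gamma_jS$. By~\eqref{thick}, $\dim Y^*=n-l+1$, and all points of the line $c^*(s):=\varphi^*(se)$ are $3\varepsilon$-deep in~$Y^*$.

The flats $\psi_j:=\gamma_j\varphi(s_je+\cdot)|_H$ have cross-sections~$\gamma_jY$. For large~$j$, the flats $\psi_j$ and~$\psi_{j+1}$ are not parallel. Otherwise $\gamma_j^{-1}\gamma_{j+1}\in\Lambda$ would move $c(s_{j+1})$ to within distance~$1$ of~$c(s_j)$. This is impossible, since $\Lambda$ preserves the distance to~$H\times\{o\}$.

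We apply Proposition~\ref{dichotomy} to the sequences $(\psi_j)$ and~$(\psi_{j+1})$. Case~(B) cannot occur, since it would require a parallel set of dimension larger than~$n$. So we obtain $\iota\colon H\times Y^*\to X$, $\psi$, $i$, $i'$, $\Omega$ and~$V$ as in~(D), and $\Omega$ contains the $2\varepsilon$-neighbourhood of~$c^*$ in~$Y^*$.

\emph{The drift is impossible.} The restriction of~$\iota$ to~$H\times c^*$ is a limit of translates of~$\varphi$, and so it is a flat~$\varphi^\sharp\in\M$. By Lemma~\ref{minlem}(1),
\[ P(\varphi^\sharp)=\iota(H\times S^*)=\Phi_\psi\bigl(H\times i(S^*)\bigr). \]
The line~$i'\circ c^*$ is at pointwise distance~$\varepsilon$ from~$i\circ c^*$. So $\Phi_\psi(H\times i'(S^*))$ is a union of flats parallel to~$\varphi^\sharp$, and therefore $i'(S^*)\subset i(S^*)$. This means that $S^*\subset\Omega$ and that $\exp\circ V$ maps~$S^*$ into itself, preserving distances.

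On $S^*=\R\times Y_{\varphi^*}$, the parallel field~$V$ is the sum of a constant multiple of~$\partial_s$ and a parallel field~$V_0$ along~$Y_{\varphi^*}$. Then $\exp\circ V_0$ is a distance-preserving self-map of~$Y_{\varphi^*}$, and Lemma~\ref{noslide} gives $V_0=0$. Thus $V$ is tangent to~$c^*$.

Now let $y\in\Omega$. As $s\to\pm\infty$, the angle at~$c^*(s)$ between $y$ and~$c^*(0)$ tends to zero. Since $V$ is parallel along the geodesic from $y$ to~$c^*(s)$, the two rays from~$y$ asymptotic to the ends of~$c^*$ start in the opposite directions~$\pm V(y)$. They form a line in~$Y^*$ parallel to~$c^*$. Hence $P(\varphi^*)$ contains $\Phi_{\varphi^*|_H}(H\times\Omega)$, which has dimension~$n$. This contradicts $\dim P(\varphi^*)=n-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{typethm}]
Consider a flat of type~$(l,d)$. If it is not extremal, then $l+d-n+1\le q-n$, and both claims follow from Proposition~\ref{first}. If it is extremal, they are Propositions~\ref{first} and~\ref{second}.
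\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
A $k$-flat has type~$(k,d)$ for some~$d\ge k$. If $d<n$, Theorem~\ref{typethm} gives rank at least $k+d-n+1\ge2k-n+1$. If $d=n$, it gives rank at least~$k$, and $k\ge2k-n+1$ because~$k<n$.
\end{proof}

\section{Applications}\label{appsec}

Combining Theorem~\ref{mainthm} with the flat torus theorem gives its geometric form.

\begin{cor}
If $X$ contains a $k$-flat with $n/2<k<n$, then $M$ contains a totally geodesic immersed flat torus of dimension~$2k-n+1\ge2$.
\end{cor}

For example, a $3$-flat in dimension five, or a $4$-flat in dimension six or seven, always forces a flat $2$-torus.

The hypothesis can also be stated in terms of the coarse geometry of the fundamental group.

\begin{cor}
If $\Z^k$ embeds quasi-isometrically into~$\pi_1(M)$, where $n/2\le k<n$, then $\pi_1(M)$ has a subgroup isomorphic to~$\Z^{2k-n+1}$.
\end{cor}
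\begin{proof}
If $X$ contains a quasi-isometric copy of~$\R^k$, then it contains a $k$-flat \cite{as}, \cite[Theorem~C]{kleiner}. Now apply Theorem~\ref{mainthm}.
\end{proof}

In~\cite{clmt}, a subgroup~$\Z^l$ is obtained from an $l$-flat with a flat tubular neighbourhood. For this conclusion, the curvature of the cross-section is irrelevant, and one dimension may be missing.

\begin{cor}
If $X$ contains a convex subset of codimension at most one that is isometric to a product~$\R^l\times Y$, then $\pi_1(M)$ contains~$\Z^l$.
\end{cor}
\begin{proof}
The flats $\R^l\times\{y\}$ have type $(l,n)$ or~$(l,n-1)$. In both cases Theorem~\ref{typethm} gives rank~$l$.
\end{proof}

\begin{rem}
The bound of Theorem~\ref{mainthm} is optimal in codimension one. In codimension two, it cannot be improved in any dimension without also solving the flat closing problem for planes in dimension four. Indeed, suppose that $N$ is a closed non-positively curved $4$-manifold whose universal covering contains a flat plane but whose fundamental group contains no~$\Z^2$. Then $N\times T^{n-4}$ has flats of dimension $k=n-2$, while its free abelian subgroups have rank at most $n-3=2k-n+1$.
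\end{rem}

\appendix
\section{Rotations make parallel sets thick}

It remains to prove the lemma used in the second step.

\begin{lem}\label{killing}
Let $\M$ be an extremal minimal set of type~$(l,n-1)$, let $\varphi\in\M$, and let $\R^l=H\oplus\R e$ be an orthogonal decomposition with~$|e|=1$. Suppose that $P:=P(\varphi|_H)=H\times Y$ has dimension~$n$, and let $c(s):=\varphi(se)$. Let $(g_t)$ be a one-parameter subgroup of~$\Isom(Y)$ such that $d(g_1c(s),c(s))$ is unbounded for~$s\ge0$. Then there is an $r>0$ such that $B(c(s),r)\subset P$ for all sufficiently large~$s$.
\end{lem}

\begin{proof}
\emph{The Killing field.} We regard $g_t$ as the isometry $\mathrm{id}\times g_t$ of~$P$. For a fixed $z\in\inte P$ we have $g_t(\exp_zw)=\exp_{g_tz}(dg_t\,w)$ whenever $\exp_zw\in P$, and the right-hand side is smooth on~$\R\times T_zX$. So the generator~$\xi$ of~$(g_t)$ is the restriction of a smooth vector field on~$X$. By continuity, the Killing identities hold on all of~$P$: the tensor~$\nabla\xi$ is skew, and $\nabla_u\nabla\xi=R(u,\xi)$. The displacement of~$g_1$ is convex along~$c$ and is bounded above by~$|\xi|$. Hence $|\xi(c(s))|\to\infty$ as $s\to\infty$.

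For $p\in X$, $v\in T_pX$ and a skew endomorphism~$D$ of~$T_pX$, let $\xi[p,v,D]$ be the vector field on~$X$ whose value at~$\exp_pw$ is~$J(1)$. Here $J$ is the Jacobi field along $t\mapsto\exp_p(tw)$ with $J(0)=v$ and $J'(0)=Dw$. This field depends smoothly on~$(p,v,D)$. Since $\xi$ is a Jacobi field along every geodesic in~$P$, it agrees on~$P$ with $\xi[p,\xi(p),\nabla\xi(p)]$ for every~$p\in P$.

\emph{Its tangential part.} Let $W:=P(\varphi)=H\times\R\times Y_\varphi$, and let $\partial_s$ be the parallel unit field of the middle factor. The submanifold $\inte W$ is a totally geodesic hypersurface, so the tangential part~$\xi^T$ of~$\xi$ is a Killing field on it. The field $U:=\nabla_{\partial_s}\xi^T$ is parallel on~$\inte W$, because $\nabla_uU=R^W(u,\xi^T)\partial_s=0$. It is orthogonal to~$\partial_s$ by skewness. It is orthogonal to~$H$ because $\xi$ is. Thus $U$ is a parallel field on~$\inte Y_\varphi$, and
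\begin{equation}\label{linear}
\xi^T(x,s+s',b)=\xi^T(x,s,b)+s'\,U(b).
\end{equation}

\emph{Passing to a limit.} Suppose that the lemma fails. Then there are $s_j\to\infty$ and points $z_j\notin P$ with $d(z_j,c(s_j))\to0$. Let
\[ N_j:=|\xi(c(s_j))|+|\nabla\xi(c(s_j))|, \]
so that $N_j\to\infty$. Passing to a subsequence, choose $\gamma_j\in\Gamma$ such that:
\begin{itemize}
\item $\gamma_j\varphi(s_je+\cdot)$ converges to a flat $\varphi^\infty\in\M$, and $\gamma_jP$ converges to a set~$P^\infty$. We write $p:=\varphi^\infty(0)$.
\item The maps $\gamma_j\Phi_\varphi(s_je+\cdot,\cdot)$ converge. By Lemma~\ref{minlem}, their limit identifies $W$ with $W^\infty:=P(\varphi^\infty)\subset P^\infty$.
\item The $1$-jets of $d\gamma_j(\xi/N_j)$ at~$\gamma_jc(s_j)$ converge to a pair~$(v,D)$ at~$p$. Then $|v|+|D|=1$.
\end{itemize}
Let $\xi_\infty:=\xi[p,v,D]$. The flow lines of $d\gamma_j(\xi/N_j)$ stay in~$\gamma_jP$ and have constant speed, and the flow preserves distances. So the flow lines of~$\xi_\infty$ starting in~$P^\infty$ exist for all times, and they define distance-preserving maps $h_t\colon P^\infty\to P^\infty$.

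Consider the unit vector at the nearest point of~$P$ to~$z_j$ that points towards~$z_j$. It makes an angle of at least~$\pi/2$ with all geodesics into~$P$. In the limit, we obtain a unit vector~$u\in T_pX$ with
\begin{equation}\label{support}
\langle u,\exp_p^{-1}z\rangle\le0\qquad\text{for all } z\in P^\infty.
\end{equation}
Since $p\in\inte W^\infty$, the vector~$u$ is normal to the hypersurface~$\inte W^\infty$. We now distinguish two cases.

\emph{Suppose that $\xi_\infty$ is not tangent to~$\inte W^\infty$ at some point~$z$.} Near~$z$, the set~$W^\infty$ coincides with the hypersurface $\exp_p(u^\perp)$. The flow line through~$z$ crosses this hypersurface transversally and lies in~$P^\infty$. This contradicts~\eqref{support}.

\emph{Suppose that $\xi_\infty$ is tangent to~$\inte W^\infty$ everywhere.} By~\eqref{linear} and $N_j\to\infty$, it equals $\kappa U$ on~$\inte W^\infty$ for some constant~$\kappa$. The skew map~$D$ then vanishes on a hyperplane, so $D=0$ and $|\kappa U|=|v|=1$.

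For small $t>0$, the map~$h_t$ agrees with $\exp\circ(t\kappa U)$ on a uniform neighbourhood of~$\varphi^\infty(\R^l)$ in~$W^\infty$, whose radius does not depend on~$t$. In particular, it moves $\varphi^\infty$ to a parallel flat with the same cross-section. By~(P2), $h_t$ maps $Y_{\varphi^\infty}$ into itself. For sufficiently small~$t$, this contradicts Lemma~\ref{noslide}.
\end{proof}

\end{document}
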